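# On Entropy and Bounded Variation for Smooth Interval Maps

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Smooth families and cycles of intervals
3. Linear models and kneading equations
4. Partitioning a parameter segment
5. Linear models for nearby maps
6. Bounded variation
7. Analytic families
8. Cubic isentropes

Appendix. Finitely many derivatives do not suffice

References

## §1. Introduction

Let $f_t$ be a smooth family of maps of a closed interval, and let $h(t)$ be the topological entropy of $f_t$. As the parameter moves, periodic orbits are created and destroyed, and $h$ rises and falls. How often can it change direction?

For a few special families the answer is as simple as possible. In the quadratic family $h$ is monotone [MTh]. For real cubic maps, Milnor and Tresser proved that the level sets of entropy, or *isentropes*, are connected [MTr]. Bruin and van Strien extended this to polynomials of every degree with real critical points [BvS1], and Kozlovski found a shorter proof [Ko]. These arguments, like those of [LSvS] for other families, depend on complex analysis.

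Monotonicity is false for general families, even unimodal ones ([Z], [NY], [Br]). With several critical points, orbit creation and annihilation are expected to interleave infinitely often, as they do near homoclinic tangencies in the plane. (See [KKY] and [MTr, Appendix C].) What has been known in general is that $h$ is continuous ([Mis], [Y]). In the unimodal case there are also Hölder estimates ([Gu], [DM]). Neither fact prevents the graph of $h$ from resembling a Brownian path, which meets a typical level uncountably often.

We will show that a definite form of monotonicity survives without any complex analysis.

> *In a $C^\infty$ family of multimodal maps, entropy has bounded variation near every map which has positive entropy and a unique measure of maximal entropy.*

Thus, along a parameter segment, $h$ is locally the difference of two monotone functions. The number of critical points is arbitrary, they may be flat, and nothing is assumed about Schwarzian derivatives or transversality. For unimodal families, positive entropy is the only hypothesis. The precise statement, 6.1, also allows several maximal measures, provided that the intervals which separate them persist. This leads to a result with no dynamical hypothesis at all.

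> *In any real analytic one-parameter family of interval maps, with compact parameter interval, almost every value of entropy is taken only finitely many times.*

Milnor and Tresser suggested that all but countably many cubic isentropes might be simple arcs [MTr, §4]. Bruin and van Strien found isentropes in higher degree which are not locally connected [BvS2], and they asked whether any isentrope is locally connected [BvS1, §1.1]. Our third result is the following.

> *In either family of real cubic maps, almost every isentrope is a simple arc of finite length.*

Here is the idea. A map of entropy $\log s$ is semiconjugate to a map with slopes $\pm s$. Over a short parameter interval, the change in this linear model is controlled by $s^{-n}$ times the distance travelled, in linear coordinates, by the $n$-th images of the folding points. One more iteration multiplies this distance by $s$, so the normalized total is almost conserved. The errors are exponentially small on each parameter interval. Yomdin's method shows that there are few enough intervals for the errors to be summable.

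Several ingredients are borrowed. The linear models are due to Parry [P] and to Milnor and Thurston [MTh]. The idea of following them through parameter space, and passing inductively to cycles of intervals, comes from Kozlovski [Ko]. Lemma 3.4 is a form of the transversality familiar for tent maps (compare [BM]). The closest earlier finiteness result appears to be that of Avila, Lyubich and de Melo [ALM]. For analytic unimodal maps with quadratic critical point, they show by complex methods that hybrid classes are analytic submanifolds.

We do not prove bounded variation at entropy zero, or at parameters where an interval separating two maximal measures breaks down. In analytic families the latter parameters form a thin set.

The paper is organized as follows. §2 contains definitions, and §3 studies the linear model of a single map. In §4 we cut a parameter segment into pieces on which the folding orbits are nearly monotone. §5 compares the models of nearby maps, and §6 proves the main theorem. The applications are in §7 and §8. The Appendix shows that $C^\infty$ cannot be replaced by $C^r$.

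## §2. Smooth Families and Cycles of Intervals

Let $I=[0,1]$, and let $\Lambda\subset\mathbb R^k$ be compact and convex. A *smooth family of $m$-modal maps* consists of maps $f_t:I\to I$, of class $C^\infty$ in $(t,x)\in\Lambda\times I$, together with $C^\infty$ functions
$$0<c_1(t)<\cdots<c_m(t)<1,$$
called the *folding points*. On the $m+1$ closed intervals which they determine, $f_t$ must be alternately increasing and decreasing, not necessarily strictly.

The function $h(t)=h(f_t)$ is continuous [MTr, 4.1]. We will also use Misiurewicz's theorem that the entropy of interval maps is lower semicontinuous in the $C^0$ topology [Mis].

Fix $f=f_{t_0}$. A *cycle* of period $q$ is a union $X=J_0\cup\cdots\cup J_{q-1}$ of disjoint closed intervals with $f(J_i)\subset J_{i+1}$, the indices being taken modulo $q$. It is *restrictive* if each endpoint of $J_i$ which is not in $\partial I$ maps to an endpoint of $J_{i+1}$. For example, $I$ is a restrictive cycle.

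The folding points in $X$ cut its intervals into closed *laps*. (A lap at the end of some $J_i$ may be a single point.) Each lap $a$ has a sign $\sigma_a=\pm1$, according as $f$ increases or decreases there. An *$n$-cylinder* is an interval $J$ such that each of $J,f(J),\dots,f^{n-1}(J)$ lies in a lap. Let $\ell_n(J)$ be the least number of $n$-cylinders which cover $J$. Then
$$h(f|X)=\lim\frac1n\log\ell_n(X)=\inf\frac1n\log\ell_n(X).$$
(See [MSz], or formulas (8) and (9) of [MTr].) Since $\ell_q(J_0)\le 2^m$, we have
$$q\,h(f|X)\le m\log2.\tag1$$

Let $Y\subset X$ be a finite union of disjoint cycles. Collapsing each interval of $Y$ to a point gives a piecewise monotone quotient map $(f|X)/Y$. An ergodic measure either lives on $Y$, or passes isomorphically to the quotient. Hence, by the variational principle,
$$h(f|X)=\max\big\{h(f|Y),\ h\big((f|X)/Y\big)\big\}.\tag2$$

**Definition.** Suppose that $h(f)>0$. A restrictive cycle $Y$ is *splitting* if $h(f|Y)=h(f/Y)=h(f)$. A cycle *persists* if, for all $t$ near $t_0$, it continues to a cycle $Y(t)$ for $f_t$ which contains the same folding points, with endpoints Lipschitz in $t$. The parameter $t_0$ is **stable** if $h(t_0)>0$ and every splitting cycle persists.

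**Lemma 2.1.** *Suppose that $h(f)>0$. If $f$ has only one measure of maximal entropy, or if $f$ is unimodal, then it has no splitting cycle. In particular $t_0$ is stable.*

**Proof.** Suppose that $Y$ is splitting. Piecewise monotone maps have ergodic measures of maximal entropy [MSz]. One such measure lives on $Y$. One for $f/Y$ has no atoms, so it lifts to a second maximal measure for $f$, giving no mass to $Y$.

If $f$ is unimodal, then $Y$ must contain the folding point. Hence $f/Y$ is semiconjugate to a tent map of slope $s=e^{h(f)}$, whose folding point has period dividing the period $q$ of $Y$. For tent maps this forces $s^q>2$: the period is at least three when $s>\sqrt2$, and the general case follows by renormalizing. This contradicts (1). ∎

## §3. Linear Models and Kneading Equations

Throughout this section $X$ is a cycle for $f$. For a function $v$ on $X$ and an interval $J=[x,y]\subset X$, write $v[J]=v(y)-v(x)$.

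**Definition.** A *linear model* for $f|X$ is a nonconstant continuous function $\pi:X\to\mathbb R$, monotone in the same sense on every $J_i$, such that
$$\pi(x)=d_a+\sigma_a\,z\,\pi(f(x))\qquad\text{for }x\text{ in the lap }a.\tag3$$
Here $0<z<1$ and the $d_a$ are constants. We call $p=(z,d)$ the *parameters* of the model.

Equivalently, $\pi[J]=z\,\pi[f(J)]$ whenever $J$ lies in a lap. It follows that $\pi$ is nonconstant on every $J_i$. It also follows that $\pi$ is constant on each interval of a cycle $Y\subset X$ with $h(f|Y)<\log(1/z)$, since $|\pi[J]|\le\text{const}\cdot z^n\ell_n(J)$.

Adding a constant $\kappa_i$ to $\pi$ on each $J_i$ changes $d_a$ by $\kappa_i-\sigma_az\kappa_{i+1}$. Since $z<1$, there is exactly one way to do this so that $d_a=0$ for the leftmost lap of every $J_i$. Let $E$ be the vector space of all such $d$. We will always assume that $d\in E$.

An increasing model semiconjugates $f|X$ to a map $T$ of the disjoint union of the intervals $\pi(J_i)$. This map has slopes $\pm1/z$, and hence entropy $\log(1/z)$.

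**Lemma 3.1.** *Let $Y\subset X$ be a finite union of disjoint cycles, possibly empty, with $h((f|X)/Y)=\log s>0$. Then there is a model with $z=1/s$ which is constant on each interval of $Y$. When $Y$ is empty, it can be chosen so that $T$ is ergodic for Lebesgue measure.*

**Proof.** We recall the construction of [MTh, §7], applying it to the quotient map. The series $L(J,\zeta)=\sum\ell_n(J)\zeta^n$, taken over the whole space, tends to infinity as $\zeta\uparrow1/s$. Let $\mu(J)$ be a limit of the ratio of $L(J,\zeta)$ to this total, taken along an ultrafilter. Then $\mu$ is additive on intervals, and $\mu(J)=\mu(f(J))/s$ on laps. In particular $\mu(J)\le s^{-n}$ on $n$-cylinders. Its distribution function is the required continuous model.

A model is determined by its parameters, as one sees by iterating (3). Thus the increasing models with $z=1/s$ and total increase $1$ form a compact convex set. Choose an extreme point. If $T$ had an invariant set of intermediate measure, then restricting Lebesgue measure to this set and to its complement would express $\pi$ as a proper convex combination. ∎

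For the rest of the section, assume that $h(f|X)=\log s>0$. Fix an increasing ergodic model $\pi$, with parameters $p_0=(z_0,d_0)$, where $z_0=1/s$.

The level sets of $\pi$ in each $J_i$ will be called *fibers*. They are closed intervals or points, and $f$ carries fibers into fibers. A cycle made up of fibers is *heavy* if its entropy is $\log s$. Each heavy cycle contains a folding point, so there are only finitely many.

**Lemma 3.2.** *Suppose that $X$ is restrictive and $h(f|X)=h(f)$. Then every heavy cycle $Y$ is a splitting cycle for $f$. It has either fewer folding points than $X$, or a longer period.*

**Proof.** Let $e$ be an endpoint of a fiber of $Y$. If $e$ is interior to $X$, then points just beyond $e$ map outside the next fiber, by (3). So $f(e)$ is an endpoint of that fiber. If $e$ is an endpoint of $X$ not in $\partial I$, the same holds because $X$ is restrictive. Thus $Y$ is restrictive. It is splitting because $T$ is a factor of $(f|X)/Y$.

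Suppose that $Y$ has the same period as $X$ and contains all of its folding points. Then each $\pi(J_i)$ has a marked point, $T$ permutes the marked points, and $T$ is linear on either side of each. The longest of these sides would be stretched by the factor $s>1$ into another side, which is impossible. ∎

A periodic orbit through a folding point is superattracting. Surround each such orbit by a small cycle $U$, which is a neighborhood of the orbit in $I$. We choose $U$ so that it is also a cycle for every nearby $f_t$, with a contracting return map. These cycles have entropy zero, so every model is constant on the intervals of $U\cap X$.

Let $\Sigma$ be the union of the heavy cycles and of the cycles $U\cap X$, for those superattracting orbits as above which lie in $X$ but not in a heavy cycle. Then $\pi$ is constant on each interval of $\Sigma$, and **no folding point of $X\smallsetminus\Sigma$ is periodic.**

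For a finite or infinite sequence of laps $w=a_0a_1\ldots$, put
$$\Phi(w;p)=\sum_j\sigma_{a_0}\cdots\sigma_{a_{j-1}}\,z^j\,d_{a_j}.$$
An infinite sequence with $f^j(x)\in a_j$ for all $j$ is a *word for $x$*. For such a word, (3) gives $\pi(x)=\Phi(w;p_0)$.

We also assign to each $x\in X$ an *address*, as follows. For each interval of $\Sigma$, choose one lap which meets it, and use this lap for all points of the interval. For $x\notin\Sigma$, use the leftmost lap containing $x$. The addresses of $x,f(x),\dots$ form the *standard sequence* $w^0(x)$. Again $\pi(x)=\Phi(w^0(x);p_0)$.

Let $c_l\in X$ be a folding point, with laps $a$ and $a'$ on its left and right. For any sequence $w$ define
$$M_l(w;p)=\Phi(aw;p)-\Phi(a'w;p)=d_a-d_{a'}+2\sigma_a z\,\Phi(w;p),$$
and put $M^0_l(p)=M_l\big(w^0(f(c_l));p\big)$. The vector $M^0(p)$ is linear in $d$, and the *kneading equations* $M^0(p_0)=0$ hold.

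Given sequences $w_l$ for the folding points outside $\Sigma$, we write $M(w;p)$ for the vector with entries $M_l(w_l;p)$ when $c_l\notin\Sigma$, and $M_l^0(p)$ when $c_l\in\Sigma$.

**Lemma 3.3.** *If each $w_l$ is a word for $f(c_l)$, then*
$$M(w;p)=(1+B(z))\,M^0(p),$$
*where $B$ is a nilpotent matrix of power series whose coefficients are at most $2$ in absolute value.*

**Proof.** If $x$ lies in the lap $a$, then
$$\Phi\big(a\,w^0(f(x));p\big)-\Phi\big(w^0(x);p\big)\tag4$$
is a signed sum of distinct terms $M_k^0(p)$. Only those folding points $c_k$ occur which equal $x$ or lie in the same interval of $\Sigma$ as $x$.

Now change the standard sequence of $f(c_l)$ into $w_l$, one letter at a time. The $j$-th change alters $\Phi$ by $\pm z^j$ times an expression (4). This gives the formula. An entry $B_{lk}$ can be nonzero only if $c_l\notin\Sigma$, and $c_k$ lies either in $\Sigma$ or in the strict forward orbit of $c_l$. These relations contain no loop, so $B$ is nilpotent. ∎

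**Lemma 3.4.** *The kernel of the derivative $DM^0(p_0)$, acting on $\mathbb R\times E$, is spanned by $(0,d_0)$.*

**Proof.** Let $(\dot z,\dot d)$ lie in the kernel. Let $v(x)$ be the derivative of $\Phi(w^0(x);p)$ at $p_0$ in this direction. The function $v$ is bounded, and it is constant on each interval of $\Sigma$. Since the derivative of (4) vanishes,
$$v(x)=\dot d_a+\sigma_a\big(z_0\,v(f(x))+\dot z\,\pi(f(x))\big)$$
throughout each closed lap $a$. By induction, every $n$-cylinder $J$ satisfies
$$v[J]=s^{-n}\,v[f^n(J)]+n\,s\,\dot z\,\pi[J].\tag5$$

*Step 1: $v$ is constant on fibers.* Let $J$ lie in a fiber, so that the last term of (5) vanishes on all subintervals. If this fiber eventually maps into a heavy cycle, then (5) gives $v[J]=0$. Otherwise there are two possibilities. Its forward orbit may meet folding points only finitely often, or it may fall into a cycle of fibers with entropy less than $\log s$. In either case $\ell_n(J)=o(s^n)$, and again (5) gives $v[J]=0$.

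Thus $v=\bar v\circ\pi$ on each $J_i$, and (5) holds for $\bar v$ and $T$, with length in place of $\pi[J]$.

*Step 2: counting pieces for $T$.* Let $K$ be a subinterval of some $\pi(J_i)$. Let $\lambda_n$ be the number of pieces into which $K$ is cut by the points $T^{-j}(\pi(c_l))$, $j<n$. Choose $r$ with $s^r\ge4$, and let $\delta>0$ be a lower bound for the gaps between cut points with $j<r$.

The images under $T^n$ of the $\lambda_n$ pieces have total length $s^n|K|$. An image of length $A$ is cut into at most $2+A/\delta$ parts during the next $r$ steps. So
$$\lambda_{n+r}\le2\lambda_n+s^n|K|/\delta,$$
an inequality of the type used in [LY]. Hence $\limsup s^{-n}\lambda_n\le C|K|$ along multiples of $r$, with $C$ independent of $K$.

*Step 3.* Summing (5) over the pieces gives
$$\big|\bar v[K]-n\,s\,\dot z\,|K|\big|\le2\sup|v|\cdot s^{-n}\lambda_n.$$
Therefore $\dot z=0$, and $\bar v$ is Lipschitz. Now (5) says that $\bar v'\circ T=\bar v'$ almost everywhere, so $\bar v'$ is constant by ergodicity. Thus $v$ is a multiple of $\pi$, plus a constant on each $J_i$. These constants vanish because $\dot d$ and $d_0$ belong to $E$. Hence $\dot d$ is a multiple of $d_0$. ∎

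**Remark 3.5.** Suppose that some model satisfies kneading equations in which all the sequences are eventually periodic. These equations form a square linear system for $d\in E$. Its determinant is a rational function of $z$ over $\mathbb Q$, and is nonzero at $z=0$. Hence $z$ is algebraic. This is the usual argument with the kneading determinant.

## §4. Partitioning a Parameter Segment

Write $\gamma^l_j(t)=f_t^j(c_l(t))$. The next lemma is an application of Yomdin's method [Y]. In dimension one the proof is short, so we include it.

**Lemma 4.1.** *Let $N\subset\Lambda$ be compact and convex, let $H=\max_Nh$, and let $\varepsilon,K>0$. There is a constant $C$ such that, for each $n\ge1$, every segment in $N$ can be cut into at most $Ce^{(H+\varepsilon)n}$ intervals. On each of these intervals, with $\eta=e^{-Kn}$:*

*(i) for all $l,l'$ and all $j\le n$, the function $\gamma_j^l-c_{l'}$ is either $\ge-\eta$ throughout or $\le\eta$ throughout;*

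*(ii) each $\gamma^l_n$ is within $\eta$ of a monotone function.*

**Proof.** We may treat each $l$ separately and then superimpose the partitions, so we omit $l$. The map $F(t,x)=(t,f_t(x))$ of $N\times I$ has entropy $H$ by Bowen's inequality [Bo]. Let $L\ge2$ be a Lipschitz constant for $F$ in the maximum norm. Choose a large integer $r$, then a large integer $q$, and then a small $\delta>0$.

Parametrize each subinterval $S$ of the segment affinely by $[0,1]$. Call $S$ *$i$-good* if the derivatives of orders $1,\dots,r$ of $(t,\gamma_{iq}(t))$ are then at most $\delta$. Subintervals of $i$-good intervals are $i$-good. The segment is covered by a bounded number of $0$-good intervals.

Let $S$ be $i$-good, let $y\in I$, and put $\varphi=(\gamma_{(i+1)q}-y)/\delta$. In the chain rule for $\varphi^{(r)}$, all terms but one are $O(\delta)$. So $|\varphi^{(r)}|\le A=2L^q$ if $\delta$ is small.

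Cut $S$ into $\lceil A^{1/r}\rceil$ equal parts. On each part, after rescaling, $|\varphi^{(r)}|\le1$, and $\varphi$ is within $1$ of a polynomial of degree less than $r$. Hence the set $\{|\varphi|\le1\}$ in this part is covered by at most $r$ intervals on which $|\varphi|\le3$. On these intervals, again rescaled, the intermediate derivatives are bounded in terms of $r$ alone. A further bounded subdivision makes them $(i+1)$-good. Thus the points of $S$ with $|\gamma_{(i+1)q}-y|\le\delta$ are covered by at most $C_rA^{1/r}$ intervals which are $(i+1)$-good.

For $r$ and then $q$ large, $(C_rA^{1/r})^{1/q}\le e^{\varepsilon/4}$. Apply this construction along each orbit in an $(n,\delta)$-spanning set for $F$. We obtain a covering of the segment by $O(e^{(H+\varepsilon/2)n})$ intervals, each of which is $i$-good for all $i$ with $iq<n$. On each of them, the functions $\gamma_j$ with $j\le n$ and the functions $c_{l'}$ have $C^r$ norms bounded independently of $n$.

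Divide each of these intervals into $\lceil C'e^{\varepsilon n/4}\rceil$ equal parts. If $r\ge4K/\varepsilon$ and $C'$ is large, then on each part the functions in (i) and (ii) are within $\eta$ of polynomials of degree less than $r$. Cut again at the isolated zeros and critical points of these polynomials, which multiplies the count by $O(n)$. The endpoints of all the resulting intervals define the required partition. ∎

## §5. Linear Models for Nearby Maps

Now let $t_0$ be stable, and put $h_0=h(t_0)$. Let $X$ be a restrictive cycle of entropy $h_0$ which persists. Choose $\pi$, $p_0$ and $\Sigma$ as in §3.

By 3.2 the heavy cycles persist. Intersecting with $X(t)$, we may assume that their continuations lie in $X(t)$. Together with the cycles $U\cap X(t)$, they form a continuation $\Sigma(t)$ of $\Sigma$. The laps of $X(t)$ correspond to those of $X$, and corresponding laps meet corresponding intervals of $\Sigma(t)$.

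Let $g_X(t)$ be the entropy of $f_t|X(t)$ after the continuations of the heavy cycles have been collapsed. Then $g_X(t_0)=h_0$ and $g_X(t)\le h(t)$. The quotient maps vary continuously, so lower semicontinuity gives $g_X(t)\to h_0$ as $t\to t_0$.

By 3.1 we can choose a model $\pi_t$ which is constant on each interval of $\Sigma(t)$, with parameters
$$p(t)=(z(t),d(t)),\qquad z(t)=e^{-g_X(t)}.$$
If each $w_l$ is a word for $f_t(c_l(t))$, then $M(w;p(t))=0$.

Fix $\rho$ with $z_0<\rho<1$. All statements below concern $t$ near $t_0$, so that $z(t)\le\rho$. Constants do not depend on $t$ or $n$. Let $\mathcal A$ be the affine space of all $(z,d)$ with $d\in E$ and $\langle d-d_0,d_0\rangle=0$.

**Lemma 5.1.** *There are $n_1$, $c>0$ and a neighborhood of $p_0$ in $\mathcal A$ with the following property. Suppose that the first $n_1$ letters of each $w_l$ begin a word for $f(c_l)$ at the parameter $t_0$. Then*
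$$|M(w;p)-M(w;p')|\ge c\,|p-p'|$$
*for all $p,p'$ in this neighborhood.*

**Proof.** By 3.3, $M(w;\cdot)$ differs from some $(1+B)M^0$ by $O(n_1\rho^{n_1})$ in the $C^1$ norm. The matrices $B$ are uniformly bounded, together with their derivatives. Since they are nilpotent, the inverses $(1+B)^{-1}$ are uniformly bounded too. As $M^0(p_0)=0$, it follows that
$$DM(w;p)=(1+B(z_0))\,DM^0(p_0)+O\big(|p-p_0|+n_1\rho^{n_1}\big).$$
By 3.4, the first term is injective on the tangent space of $\mathcal A$, with a uniform lower bound. Integrate along the segment from $p$ to $p'$. ∎

**Lemma 5.2.** *After multiplying $\pi_t$ by a nonzero constant, we have $p(t)\in\mathcal A$ and $p(t)\to p_0$ as $t\to t_0$.*

**Proof.** First normalize so that $|d(t)|=|d_0|$. Laps are closed. So for any fixed $n$ and $t$ close enough to $t_0$, the first $n$ letters of a word for $f_t(c_l(t))$ also begin a word for $f(c_l)$. By 3.3 it follows that $M^0(p(t))\to0$.

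Thus any limit $d$ of the $d(t)$ satisfies $M^0(z_0,d)=0$. Since $M^0$ is linear in $d$, Lemma 3.4 gives $d=\pm d_0$. Now rescale. ∎

In particular the functions $\pi_t$ are uniformly bounded.

**Lemma 5.3.** *There is $\alpha>0$ such that*
$$|\pi_t(x)-\pi_{t'}(x')|\le C\big(|p(t)-p(t')|+|t-t'|^\alpha+|x-x'|^\alpha\big)$$
*whenever $x\in J_i(t)$ and $x'\in J_i(t')$.*

**Proof.** First take $t=t'$. Choose $r$ with $2^m\rho^r\le\frac12$. Let $J\subset X(t)$ be an interval such that $J,\dots,f_t^r(J)$ all have length less than a small constant $\delta$. Then each of them contains at most one folding point.

Suppose that the same folding point lies in two of these intervals. For small $\delta$ and $t$ near $t_0$, that point must be periodic at $t_0$. Then the earlier interval lies in one of the cycles $U$, so $\pi_t[J]=0$. Otherwise at most $m$ of the intervals are folded, and each fold costs at most a factor of $2$. In either case
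$$|\pi_t[J]|\le2^m\rho^r\,|\pi_t[f_t^r(J)]|\le\tfrac12\,|\pi_t[f_t^r(J)]|.$$
The maps are uniformly Lipschitz, so this can be repeated a number of times proportional to $\log(1/|J|)$. Hence the $\pi_t$ are uniformly Hölder, with some exponent $\alpha$.

Call $w=a_0\ldots a_{n-1}$ an *$\eta$-word* for $x$ at $t$ if each $f_t^j(x)$ lies in the same interval of $X(t)$ as the lap $a_j$, and within $\eta$ of this lap. At each step, (3) then holds with error $O(\eta^\alpha)$. The errors sum geometrically, so
$$\pi_t(x)=\Phi(w;p(t))+\sigma_{a_0}\cdots\sigma_{a_{n-1}}\,z(t)^n\,\pi_t(f_t^n(x))+O(\eta^\alpha).\tag6$$

Now let $\Delta=|t-t'|+|x-x'|$, and let $n$ be a small multiple of $\log(1/\Delta)$. The two orbits stay within $O(\sqrt\Delta)$ of each other for $n$ steps. So the first $n$ letters of a word for $x$ at $t$ form an $O(\sqrt\Delta)$-word for $x'$ at $t'$. Apply (6) to both points and subtract. Since $\Phi(w;p)$ is uniformly Lipschitz in $p$, the lemma follows with a smaller $\alpha$. ∎

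Fix this $\alpha$, and choose $K$ with $\alpha K\ge2h_0+1$. For the folding points $c_l\in X\smallsetminus\Sigma$, put
$$x_n^l(t)=\pi_t\big(\gamma_n^l(t)\big).$$

**Lemma 5.4.** *Let $n$ be large. Let $Q$ be a parameter interval near $t_0$ on which 4.1(i) holds with $\eta=e^{-Kn}$. Then for $t,t'\in Q$,*
$$|p(t)-p(t')|\le C\,z(t)^n\sum_l\big|x^l_n(t)-x^l_n(t')\big|+C\eta^\alpha,\tag7$$
*and*
$$z(t)\,\big|x^l_{n+1}(t)-x^l_{n+1}(t')\big|\le\big|x^l_n(t)-x^l_n(t')\big|+C|p(t)-p(t')|+C\eta^\alpha.\tag8$$

**Proof.** By 4.1(i), for each $l$ and each $j\le n$ there is a single lap $a_j$ which stays within $\eta$ of $\gamma^l_j$ throughout $Q$. Thus $w_l=a_1\ldots a_{n-1}$ is an $\eta$-word for $\gamma_1^l(t)$ at every $t\in Q$. Because $Q$ is near $t_0$ and $\eta$ is small, these sequences satisfy the hypothesis of 5.1.

Applying (3) on the two sides of $c_l$ gives $d_a-d_{a'}+2\sigma_az\,x^l_1=0$. Substituting (6), we get
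$$M_l(w_l;p(t))=\pm2\,z(t)^n\,x_n^l(t)+O(\eta^\alpha),$$
with a sign which is constant on $Q$. The entries of $M(w;p(t))$ belonging to folding points in $\Sigma$ vanish exactly. Hence 5.1 gives
$$c\,|p(t)-p(t')|\le2z(t)^n\sum_l|x^l_n(t)-x^l_n(t')|+Cn\rho^n|z(t)-z(t')|+C\eta^\alpha.$$
For large $n$ the middle term can be absorbed on the left. This proves (7).

For (8), write $x^l_n=d_{a_n}+\sigma_{a_n}z\,x^l_{n+1}+O(\eta^\alpha)$ at $t$ and at $t'$, and subtract. ∎

## §6. Bounded Variation

**Main Theorem 6.1.** *Let $t_0$ be a stable parameter in a smooth family of $m$-modal maps. Then there are a neighborhood $N$ of $t_0$ in $\Lambda$ and a constant $C$ such that the total variation of $h$ along every straight segment in $N$ is at most $C$.*

**Proof.** Start with the cycle $I$, pass to its heavy cycles, then to their heavy cycles, and so on. By 3.2 and (1), this produces a finite collection of restrictive cycles $X$. All of them persist and have entropy $h_0$. By repeated use of (2),
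$$h(t)=\max_X\,g_X(t)\tag9$$
for $t$ near $t_0$.

The results of §5 apply to each $X$, and we may use the same $\rho$, $\alpha$ and $K$ for all of them. Put
$$\beta=\min\{\alpha h_0/2,\ \log(1/\rho)\}.$$
This number is not affected by shrinking the neighborhood of $t_0$. So we can choose a compact convex neighborhood $N$ on which
$$h_0-\beta/4\le g_X(t)\le h(t)\le h_0+\beta/4$$
for every $X$.

Take any segment in $N$. Let $\mathcal P_n$ be the common refinement of the partitions given by 4.1, with $\varepsilon=\beta/4$, at all stages up to $n$. For each $j\le n$ we also include the division into $\lceil e^{h_0j/2}\rceil$ equal parts. These partitions are nested, their mesh is $O(e^{-h_0n/2})$, and
$$\#\mathcal P_n\le Ce^{(h_0+\beta/2)n}.\tag{10}$$

Fix one of the cycles $X$. For an interval $Q$ with endpoints $t_Q<t'_Q$, write $\Delta_Qu=|u(t'_Q)-u(t_Q)|$. Define
$$V_n=\sum_{Q\in\mathcal P_n}z(t_Q)^n\sum_l\Delta_Qx_n^l.$$
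We will show that $V_n$ is bounded.

Let $n$ be large and let $Q\in\mathcal P_n$. By (7), the parameters $p(t)$ vary by $O(\rho^n)=O(e^{-\beta n})$ on $Q$.

Next we claim that $x_n^l$ is within $O(e^{-\beta n})$ of a monotone function on $Q$. Take the monotone function of 4.1(ii), and move each of its values to the nearest point of the appropriate interval of $X(t_Q)$. The result is still monotone. It differs from $\gamma_n^l$ by $O(e^{-h_0n/2})$, since the endpoints of $X(t)$ are Lipschitz. Compose with the monotone function $\pi_{t_Q}$, and use 5.3. This proves the claim.

Consequently, if $\mathcal P_{n+1}$ divides $Q$ into $\nu_Q$ intervals $Q'$, then
$$\sum_{Q'}\Delta_{Q'}x^l_n\le\Delta_Qx_n^l+C\nu_Q\,e^{-\beta n}.\tag{11}$$
By (8), each of these intervals satisfies
$$z(t_{Q'})\,\Delta_{Q'}x^l_{n+1}\le\Delta_{Q'}x^l_n+Ce^{-\beta n}.\tag{12}$$
Finally, with $z_+=e^{-(h_0-\beta/4)}$,
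$$|z(t_{Q'})^n-z(t_Q)^n|\le Cn\,z_+^n\,e^{-\beta n}.\tag{13}$$

Multiply (12) by $z(t_{Q'})^n$ and sum. Using (13), (11) and (10), we obtain
$$V_{n+1}\le V_n+Cn\,z_+^n\,e^{-\beta n}\,\#\mathcal P_{n+1}\le V_n+Cn\,e^{-\beta n/4}.$$
The errors are summable. Hence $V_n$ is bounded, independently of $n$ and of the segment.

Now (7) gives
$$\sum_{Q\in\mathcal P_n}\Delta_Qz\le CV_n+Ce^{-\alpha Kn}\,\#\mathcal P_n\le C.$$
The same kind of bound holds for $g_X=-\log z$. By (9), it also holds for $\sum_Q\Delta_Qh$. Since $h$ is continuous and the mesh of $\mathcal P_n$ tends to zero, these sums converge to the total variation of $h$ along the segment. ∎

Together with 2.1, this proves the first statement of the Introduction. It has the following special case.

**Corollary 6.2.** *In a $C^\infty$ one-parameter family of unimodal maps, $h$ has bounded variation on every compact interval where it is positive.*

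**Corollary 6.3.** *Near a stable parameter in the interior of $\Lambda$, the distributional gradient of $h$ is a finite measure. For almost every $h_*$, the region $\{h>h_*\}$ has finite perimeter there.*

**Proof.** The variation of $h$ is uniformly bounded on lines parallel to the coordinate axes. Apply the slicing criterion and the coarea formula for functions of bounded variation [EG, Chapter 5]. ∎

## §7. Analytic Families

In this section $\Lambda\subset\mathbb R^k$ is a compact box. We assume only that $f_t(x)$ is real analytic on a neighborhood of $\Lambda\times I$, and that $f_t(I)\subset I$. Critical points may be created or may collide.

**Lemma 7.1.** *For each $h_1>0$ there is a closed subanalytic set $\mathcal E\subset\Lambda$ of dimension less than $k$ with the following property. If $t_0\notin\mathcal E$ and $h(t_0)\ge h_1$, then near $t_0$ the maps form a smooth family in the sense of §2, and $t_0$ is stable.*

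**Proof.** We use the finiteness and cell decomposition theorems for bounded subanalytic sets [DrM]. The number of laps of $f_t$ is uniformly bounded. By (1), there is therefore a bound $P$ for the period of any cycle of entropy at least $h_1$.

If such a cycle is restrictive, then the orbit of each endpoint either repeats or reaches $\partial I$ within $2P$ steps. So every endpoint and every folding point is a zero of one of the functions
$$\partial_xf_t,\qquad f_t^i-f_t^j,\qquad f_t^i,\qquad f_t^i-1\qquad(0\le i,j\le2P,\ i\ne j).$$

If one of these vanishes identically in $x$, then $h(t)=0$. So we may assume that this happens only on a proper analytic subset of $\Lambda$, which we include in $\mathcal E$.

Outside a further subanalytic set of dimension less than $k$, the zeros in $I$ are locally given by finitely many disjoint analytic graphs $x_i(t)$. We may also arrange that the sign of $\partial_xf_t$ between consecutive graphs, and the signs of all differences $f_t(x_i(t))-x_j(t)$, are locally constant. These signs determine the folding points. They also determine which intervals $[x_i(t),x_j(t)]$ map into which. Hence every restrictive cycle of period at most $P$ persists. ∎

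Thus 6.1 and 6.3 hold outside $\mathcal E$. This applies in particular to real polynomials of any degree, whether or not their critical points are real. When $k=1$, the set $\mathcal E$ is finite.

**Theorem 7.2.** *Let $f_t$, $t\in[0,1]$, be a real analytic family of maps of $I$. On the open set $\{h>0\}$, the function $h$ has locally bounded variation outside a set of parameters which has no accumulation point in $\{h>0\}$. For Lebesgue almost every $h_*$, the set $\{t:h(t)=h_*\}$ is finite.*

**Proof.** The first statement follows from 7.1 and 6.1.

By Banach's theorem [Ba], the total variation of a continuous function equals the integral of the number of preimages of a point. Consider the countably many rational intervals on which $h$ has bounded variation. Almost every $h_*$ has only finitely many preimages in each of them. Discard also the value $0$ and the countably many values taken at exceptional parameters. For each remaining $h_*$, the compact set $\{h=h_*\}$ is covered by finitely many of these intervals. ∎

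**Remark.** A function has only countably many local extreme values. So for almost every $h_*$, the graph of $h$ actually crosses the level $h_*$ at each of these finitely many parameters. The crossings are alternately upward and downward. Antimonotonicity of periodic orbits is therefore compatible with a very simple picture at a typical level of entropy.

## §8. Cubic Isentropes

Fix either of the two shapes of real cubic maps, and let
$$P^2=\{(p_1,p_2)\in[0,1]^2:\ p_1+p_2\ge1\}$$
be the triangle of critical values of [MTr, §3]. These maps send $\partial I$ into itself. Entropy vanishes on the edge $p_1+p_2=1$. Away from this edge, the maps form locally a smooth bimodal family [MTr, 3.2 and Appendix A].

Every isentrope is connected and does not separate the plane [MTr, 9.4 and 9.5]. For $0<h_*<\log3$, continuity shows that it meets the edges $p_1=1$ and $p_2=1$, at distinct points.

**Lemma 8.1.** *If $e^{h(t_0)}$ is transcendental, then $t_0\in P^2$ is stable.*

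**Proof.** Let $Y$ be a splitting cycle. Apply 3.5 to a model for $f|Y$. It shows that $Y$ contains a folding point with no eventually periodic word. Now apply 3.5 to a model for $f$ which is constant on the intervals of $Y$, using periodic sequences for the folding points in $Y$. It shows that there is also such a point outside $Y$.

So neither of the two critical points has an eventually periodic word. In particular neither has a finite orbit. Also no periodic orbit has multiplier $1$, since by Fatou's theorem it would attract a critical point.

The endpoints of $Y$ form a finite invariant set, which therefore contains no critical point or critical value. By the implicit function theorem these endpoints continue smoothly, with the same dynamics. The critical values in $Y$ remain interior to the continued intervals. Hence $Y$ persists. ∎

**Theorem 8.2.** *For almost every $h_*\in(0,\log3)$, the isentrope $\{h=h_*\}\subset P^2$ is a simple arc of finite length.*

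**Proof.** Consider rational rectangles $R\subset P^2$, with sides parallel to the axes, in which the variation of $h$ along segments is bounded by some constant $C$. By 6.1, every stable parameter has such a rectangle as a neighborhood in $P^2$.

Divide $R$ into $n^2$ congruent rectangles, and let $\nu_n(h_*)$ be the number of them which meet the isentrope. The isentrope is connected and reaches $\partial P^2$. So if it meets one of the small rectangles, it meets the boundary of that rectangle. The set of values of $h$ on this boundary has measure at most the variation of $h$ along it. Therefore
$$\int\nu_n(h_*)\,dh_*\le4C(n+1).$$
By Fatou's lemma, $\liminf\nu_n(h_*)/n<\infty$ for almost every $h_*$. For these values the isentrope has finite one-dimensional Hausdorff measure in $R$.

There are only countably many rectangles $R$, and only countably many $h_*$ with $e^{h_*}$ algebraic. By 8.1 and compactness, almost every isentrope is thus a continuum of finite length. Such a continuum is a Lipschitz image of an interval, and hence is locally connected [AO].

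By Moore's theorem [Mo], only countably many disjoint planar sets can contain a simple triod. A nondegenerate locally connected continuum with no simple triod is an arc or a simple closed curve [N, 8.40]. The second possibility is excluded, since isentropes do not separate the plane. ∎

## Appendix. Finitely Many Derivatives Do Not Suffice

For every finite $r$, Corollary 6.2 is false for $C^r$ families, even when each individual map is $C^\infty$.

Let $f$ be a concave $C^\infty$ map of $I$, symmetric about $\frac12$, with $f(\frac12)=1$ and $f(x)=\lambda x$ near $0$. Choose $\lambda$ so large that
$$\theta=\frac{\log2}{\log(\lambda/2)}\le\frac1{2r+1}.$$

For small $\eta>0$, the entropy of $(1-\eta)f$ is carried by an invariant interval contained in $[\eta,1]$. This map multiplies points near $0$ by at least $\lambda/2$, and all points of the left lap by at least $3/2$. So no orbit in the invariant interval makes $n$ consecutive visits to the left lap, for some
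$$n\le\frac{\log(1/\eta)}{\log(\lambda/2)}+C.$$
The words in two letters with no such run have growth number $\gamma$, where $\gamma^n(2-\gamma)=1$. Hence $2-\gamma\ge2^{-n}$, and
$$h\big((1-\eta)f\big)\le\log2-c\,\eta^\theta.$$

Now let $\eta(t)$ be a sum of disjoint rescaled copies of one smooth bump, the $k$-th copy having width proportional to $k^{-2}$ and height proportional to $k^{-2r-1}$. This function is of class $C^r$. The family $(1-\eta(t))f$ has entropy $\log2$ between the bumps, and positive entropy throughout if the heights are small. The total variation of its entropy is at least a constant times $\sum k^{-(2r+1)\theta}$, which is infinite.

## References

[ALM] A. Avila, M. Lyubich and W. de Melo, "Regular or stochastic dynamics in real analytic families of unimodal maps", *Invent. Math.* **154** (2003) 451–550.

[AO] G. Alberti and M. Ottolini, "On the structure of continua with finite length and Gołąb's semicontinuity theorem", *Nonlinear Anal.* **153** (2017) 35–55.

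[Ba] S. Banach, "Sur les lignes rectifiables et les surfaces dont l'aire est finie", *Fund. Math.* **7** (1925) 225–236.

[BM] K. Brucks and M. Misiurewicz, "The trajectory of the turning point is dense for almost all tent maps", *Ergodic Theory Dynam. Systems* **16** (1996) 1173–1183.

[Bo] R. Bowen, "Entropy for group endomorphisms and homogeneous spaces", *Trans. Amer. Math. Soc.* **153** (1971) 401–414.

[Br] H. Bruin, "Non-monotonicity of entropy of interval maps", *Phys. Lett. A* **202** (1995) 359–362.

[BvS1] H. Bruin and S. van Strien, "Monotonicity of entropy for real multimodal maps", *J. Amer. Math. Soc.* **28** (2015) 1–61.

[BvS2] H. Bruin and S. van Strien, "On the structure of isentropes of polynomial maps", *Dyn. Syst.* **28** (2013) 381–392.

[DM] N. Dobbs and N. Mihalache, "Diabolical entropy", *Commun. Math. Phys.* **365** (2019) 1091–1123.

[DrM] L. van den Dries and C. Miller, "Geometric categories and o-minimal structures", *Duke Math. J.* **84** (1996) 497–540.

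[EG] L. C. Evans and R. F. Gariepy, *Measure Theory and Fine Properties of Functions* (CRC Press, 1992).

[Gu] J. Guckenheimer, "The growth of topological entropy for one dimensional maps", *Springer Lecture Notes* **819** (1980) 216–223.

[KKY] I. Kan, H. Koçak and J. A. Yorke, "Antimonotonicity: concurrent creation and annihilation of periodic orbits", *Annals of Math.* **136** (1992) 219–252.

[Ko] O. Kozlovski, "On the structure of isentropes of real polynomials", *J. London Math. Soc.* **100** (2019) 159–182.

[LSvS] G. Levin, W. Shen and S. van Strien, "Monotonicity of entropy and positively oriented transversality for families of interval maps", arXiv:1611.10056.

[LY] A. Lasota and J. A. Yorke, "On the existence of invariant measures for piecewise monotonic transformations", *Trans. Amer. Math. Soc.* **186** (1973) 481–488.

[Mis] M. Misiurewicz, "Horseshoes for mappings of the interval", *Bull. Acad. Polon. Sci.* **27** (1979) 167–169.

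[Mo] R. L. Moore, "Concerning triods in the plane and the junction points of plane continua", *Proc. Nat. Acad. Sci. USA* **14** (1928) 85–88.

[MSz] M. Misiurewicz and W. Szlenk, "Entropy of piecewise monotone mappings", *Studia Math.* **67** (1980) 45–63.

[MTh] J. Milnor and W. Thurston, "On iterated maps of the interval", *Springer Lecture Notes* **1342** (1988) 465–563.

[MTr] J. Milnor and C. Tresser, "On entropy and monotonicity for real cubic maps", with an appendix by A. Douady and P. Sentenac, *Commun. Math. Phys.* **209** (2000) 123–178.

[N] S. B. Nadler, *Continuum Theory: An Introduction* (Marcel Dekker, 1992).

[NY] H. E. Nusse and J. A. Yorke, "Period halving for $x_{n+1}=MF(x_n)$ where $F$ has negative Schwarzian derivative", *Phys. Lett. A* **127** (1988) 328–334.

[P] W. Parry, "Symbolic dynamics and transformations of the unit interval", *Trans. Amer. Math. Soc.* **122** (1966) 368–378.

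[Y] Y. Yomdin, "Volume growth and entropy", *Israel J. Math.* **57** (1987) 285–300.

[Z] A. Zdunik, "Entropy of transformations of the unit interval", *Fund. Math.* **124** (1984) 235–241.
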